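# Distributed DFS in Undirected Graphs: Nearly Optimal via Shallow Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes a depth first search (DFS) tree of an undirected network with $n$ vertices and diameter $D$ in $\tilde O(D+\sqrt n)$ rounds of the CONGEST model. The previous bound was $\tilde O(\sqrt{Dn}+n^{3/4})$. We also prove that $\Omega(\sqrt n/\log n)$ rounds are necessary when $D=O(\log n)$, whichever DFS tree is returned. This determines the round complexity of the problem up to polylogarithmic factors. On networks that exclude a fixed minor, the algorithm takes $\tilde O(D)$ rounds.

## 1 Introduction

Depth first search is one of the basic ways to explore a graph. Since the work of Tarjan [22], it has been the starting point of linear time algorithms for cut vertices, planarity and many other problems.

In the distributed setting, a connected undirected graph $G$ is also the communication network. In the CONGEST model, every vertex has an $O(\log n)$-bit identifier and initially knows only its own edges. In each round it may send $O(\log n)$ bits to each neighbour. The *distributed DFS problem* is the following: one vertex is designated as the root, and every other vertex must learn its parent in some DFS tree with that root.

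Many global problems, including minimum spanning tree and minimum cut, need $\tilde\Theta(D+\sqrt n)$ rounds in this model [8, 15, 21]. Whether DFS belongs to this group has remained open.

### 1.1 Previous Results on Distributed DFS

Awerbuch [2] gave an $O(n)$ round algorithm in 1985. The first sublinear bounds came in 2017, from Ghaffari and Parter [14]. Their randomized algorithms take $\tilde O(D)$ rounds on planar networks and $\tilde O(\sqrt{Dn}+n^{3/4})$ rounds on general networks. Jauregui, Montealegre and Rapaport [17] later made the planar result deterministic. To our knowledge, the general bound has not been improved, and no lower bound beyond $\Omega(D)$ was known when any DFS tree is acceptable.

### 1.2 Familiarizing with the Problem

We use the standard characterization of DFS trees.

**Lemma 1 (DFS property).** *A rooted spanning tree of an undirected graph is a DFS tree if and only if every edge of the graph joins an ancestor to a descendant.*

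A *separator* of a graph with $N$ vertices is a vertex set whose removal leaves components of at most $N/2$ vertices. Aggarwal and Anderson [1] reduced DFS to the following problem (see Section 5).

**Problem 1.** *Find a few vertex-disjoint paths whose union is a separator.*

One starts with $N$ one-vertex paths and repeatedly joins paths to each other. A path can only be extended at its end, so a prefix often has to be discarded first. The discarded prefixes must not create a large component.

This is easy when degrees are bounded. Fix a connected set of more than $N/2$ vertices outside the paths, and trim each path until its end touches that set. The discarded vertices lie outside the set, so they create no large component. A spanning tree of the set then joins a constant fraction of the ends in pairs.

High degrees cause two difficulties. First, a spanning tree may route all the ends through one vertex, although other routes exist. Second, if such a bottleneck is deleted, the paths must be trimmed again and may meet a new bottleneck. This can repeat for a long time, and every deleted vertex costs one more path in the separator.

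### 1.3 Overview of the Previous Results

Aggarwal and Anderson [1] avoid both difficulties by computing an exact minimum weight matching. Later adaptations [5, 12, 14, 16] extend and retract the paths gradually, and treat the last few paths separately. Balancing these two parts leads to polynomial bounds such as $n^{3/4}$.

Our starting point is the fault tolerant DFS algorithm of Baswana, Gupta and Tulsyan [3]. They split a DFS tree into heavy paths and contract each path. The result is a *shallow tree*: it has logarithmic height, and every edge of the graph joins an ancestor to a descendant. They then explore the graph by treating each path as a super vertex and consuming half of a path at every visit. This path halving goes back to [1].

Their shallow tree is derived from a DFS tree that is already known. We show that a weaker shallow tree can be built first, and that a DFS tree can be derived from it.

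### 1.4 Our Contribution

We replace the paths of the shallow tree by connected subgraphs of polylogarithmic degree. These can be grown by local merging, and their low degree removes the first difficulty above. A randomized search for the trimming points, followed by a matching argument, removes the second. We obtain the following theorems.

**Theorem 1.** *There is a randomized CONGEST algorithm that computes a DFS tree with any given root, with high probability, in $\tilde O(D+\sqrt n)$ rounds. On networks that exclude a fixed minor it takes $\tilde O(D)$ rounds.*

**Theorem 2.** *Every CONGEST algorithm that computes a DFS tree with probability at least $2/3$ needs $\Omega(\sqrt n/\log n)$ rounds on some networks of diameter $O(\log n)$.*

The highlights are as follows.

*Nearly optimal round complexity.* Theorem 2 shows that the term $\sqrt n$ is necessary. The term $D$ is necessary already on a path, where the middle vertex must learn which end is the root.

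*Beyond planar networks.* The $\tilde O(D)$ bound uses no embedding. To our knowledge it was previously known only for planar networks.

*Elementary subroutines.* The algorithm uses only connectivity, sums over trees and maximal matchings. It needs no flow computation and no maximum matching.

**Table 1.** Rounds needed to compute a DFS tree.

| | [2] | [14] | [17] | New |
|---|---|---|---|---|
| General networks | $O(n)$ | $\tilde O(\sqrt{Dn}+n^{3/4})$ | – | $\tilde O(D+\sqrt n)$ |
| Planar networks | $O(n)$ | $\tilde O(D)$ | $\tilde O(D)$ | $\tilde O(D)$ |
| Fixed minor excluded | $O(n)$ | as for general networks | – | $\tilde O(D)$ |
| Randomized | no | yes | no | yes |

Several ingredients have earlier sources. Theorem 3 below is a distributed and weaker form of the low-degree decomposition of Duan and Pettie [10], which builds on Fürer and Raghavachari [11]. Faster sequential versions appear in [4, 19], and degree-bounded merging was used for distributed spanning trees in [9]. Long and short paths are due to [1], and trimming a separator appears in Kao [18]. Our sampling is in the spirit of Clarkson [7], and the matching argument is an approximate crown decomposition [6]. The lower bound network is based on those of [8, 21].

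### 1.5 Organisation of the Paper

Section 2 describes the tools we use. Section 3 builds the shallow tree of clusters. Section 4 uses it to solve Problem 1, and Section 5 derives the DFS tree. Section 6 proves the lower bound.

## 2 Preliminaries

### 2.1 Notations

- Logarithms are to base 2, and $\tilde O$ hides factors polylogarithmic in $n$.
- *With high probability* (w.h.p.) means with probability at least $1-n^{-c}$, for a constant $c$ of our choice.
- $n$ always denotes the size of the whole network. All vertices can learn it in $O(D)$ rounds.
- $|P|$ is the number of vertices of a path $P$.
- Vertices of a minor of the network are called *nodes*. Minors may have parallel edges.

### 2.2 Minor Aggregation

We describe the algorithm in the Minor-Aggregation model [15, 23], in which vertices and edges both compute. An *aggregation round* has three parts.

1. Each edge decides whether to be contracted.
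2. Each resulting node learns an aggregate, such as a sum or a minimum, of $\tilde O(1)$-bit values supplied by its vertices.
3. Each remaining edge learns the aggregates of its two ends and supplies a value to each end. Each node learns an aggregate of the values supplied to it.

We use two known facts.

**Fact 1** ([15], using [13]). *An aggregation round can be simulated in $\tilde O(D+\sqrt n)$ CONGEST rounds, and in $\tilde O(D)$ rounds if the network excludes a fixed minor.*

**Fact 2** ([15]). *An algorithm in this model can be run on a minor, and on vertex-disjoint connected subgraphs simultaneously, with constant overhead. In $\tilde O(1)$ aggregation rounds one can compute a spanning forest, root its trees at chosen nodes, and compute all subtree sums and ancestor sums.*

The following tasks therefore also take $\tilde O(1)$ aggregation rounds.

- Numbering the vertices along a path, by ancestor sums.
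- Marking the tree paths from given nodes to the root, by subtree sums.
- Letting each node choose an incident edge with probability proportional to given polynomially bounded integer weights. The node draws a random number and does a binary search on edge identifiers.
- Computing a maximal matching w.h.p., by Luby's algorithm [20]. In each of $O(\log n)$ repetitions, a remaining edge joins the matching if its random priority is the smallest at both of its ends.

### 2.3 Pairing in a Low-Degree Forest

**Lemma 2.** *Let a forest of maximum degree at most $\Delta$ have $w$ marked nodes, and suppose no tree has exactly one of them. In $\tilde O(1)$ aggregation rounds we can find at least $w/(8\Delta)$ node-disjoint paths, each joining two marked nodes.*

*Proof.* It suffices to treat one tree with $w\ge2$ marks. Root it and delete the nodes with no mark in their subtree. Let every unmarked node select one child. The selected edges split the tree into $w$ downward paths, called *legs*, each ending at a mark.

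Every leg except the topmost hangs from a node of another leg. Colour each leg by the parity of the number of legs above it. For one of the two colours, at least $(w-1)/2\ge w/4$ legs hang from legs of that colour. Keep one of them per node, so that at least $w/(4\Delta)$ are kept.

Consider a leg of the chosen colour, with kept legs hanging at $v_1,\dots,v_j$ from top to bottom. Join the marks of the legs at $v_1$ and $v_2$, then those at $v_3$ and $v_4$, and so on. If $j$ is odd, join the last one to the mark of the leg itself. This gives $\lceil j/2\rceil$ paths. All the paths are disjoint, because the kept legs have the other colour. Each operation is a subtree sum, an ancestor sum or an aggregate. ∎

## 3 Shallow Tree of Clusters

Let $H$ be a minor of the network, let $A$ be a nonempty set of its nodes, called *terminals*, and let $0<\varepsilon\le1/2$. We compute a low-degree subgraph $F$ that connects the terminals wherever this is possible without using a small set $B$ of nodes.

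Initially $F$ contains all nodes and no edges, and edges are only ever added. The components of $F$ are called *clusters*. Each cluster is *active* or *dormant*.

The computation has $L=\lceil\log n\rceil+1$ *levels*. Level $i$ starts with a set $U_i$ of nodes, and the active clusters are then exactly those that meet $U_i$. During the level, some nodes of active clusters become *blocked*. They form a set $B_i$, which is empty at the start of the level. We put
$$U_1=V(H),\qquad U_{i+1}=A\cup B_i .$$

The *rank* of a dormant cluster is the last level at which it was active. A *region* is a component of the subgraph of $H$ induced by the dormant clusters.

**Definition 1.** A *route* leads from an unblocked node of one active cluster to an unblocked node of another active cluster. It is either a single edge, or an edge into a region together with an edge out of the same region.

Each level will end with no route left. Thus, at the end of level $i$, no two active clusters are connected in $H-B_i$. This has the following consequence.

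**Lemma 3 (Shallow tree property).** *Suppose all earlier levels ended with no route. Then every connected union of dormant clusters contains exactly one cluster of maximum rank.*

*Proof.* Suppose it contains two clusters of the maximum rank $j$. Neither has changed since the end of level $j$, when both were active. The union contains no node of $B_j$, since those nodes were in active clusters at level $j+1$. So the two clusters were connected in $H-B_j$, a contradiction. ∎

We call this cluster of a region its *top*, and its rank the *rank of the region*. Deleting the top leaves components of smaller rank, each with its own top. Hence the clusters of a region form a tree of height at most $L$ in which edges of $H$ only join ancestors to descendants. This is our counterpart of the shallow tree of [3].

A route through a region has the rank of that region. A route consisting of one edge has rank $0$.

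### 3.1 Merge Procedure

Let $T=\lceil c_0\log^2n\rceil$ for a large constant $c_0$, and let $b=\lceil16T/\varepsilon\rceil$. A level consists of $\lceil3\log n\rceil+1$ *phases*, and a phase consists of $T$ *steps*. Regions and tops in Algorithm 1 are those at the start of the step.

> **Algorithm 1: one step**
>
> 1. Every active cluster becomes a *head* or a *tail* by a fair coin.
> 2. Every tail that has a route to a head *picks* one, uniformly among its routes to heads of the largest rank.
> 3. In every region used by at least $b$ picks, the top becomes active. Picks through a region used by more than $b$ picks are dropped.
> 4. Every node at which at least $b$ of the remaining picks end is blocked. Picks ending at a node where more than $2b$ of them end are dropped.
> 5. The edges of the surviving picks are added to $F$. In each region used by a surviving pick, take a spanning tree rooted at a node of the top. Add to $F$ the tree paths from the ends of those edges to the root. Every cluster that is thereby joined to an active cluster becomes active.

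Two properties are immediate. An active cluster changes only by being joined to another active cluster. A region that changes at all was used by some pick, and it loses its top.

### 3.2 Correctness of the Merge Procedure

Call an active cluster *open* if some route starts in it, and *closed* otherwise. For an open cluster $g$, let $r(g)$ be the largest rank of a route from $g$, and let $d(g)$ be the number of its routes of that rank.

**Lemma 4.** *A closed cluster stays unchanged and closed until the end of the level. If a step leaves an open cluster $g$ unchanged, then every route from $g$ after the step either existed before it with the same rank, or has rank less than the previous $r(g)$.*

*Proof.* Routes are reversible, so no pick starts or ends in a closed cluster. Such a cluster is therefore unchanged.

Let $g$ be any unchanged active cluster, and consider a route from $g$ after the step. Let $ux$ be its first edge, with $u\in g$. If $x$ was active before the step, or lay in a region that did not change, then the route existed before.

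Otherwise $x$ lay in a region $K$ that changed. Some pick used $K$, so $K$ was adjacent to unblocked nodes of two different active clusters. At least one of these is not $g$, so $g$ had a route through $K$. Since $K$ lost its top, the new route has smaller rank than that one.

In both cases $g$ was open before the step. This proves both statements. ∎

**Lemma 5.** *W.h.p., every cluster that is open at the start of a phase is joined to another active cluster, or becomes closed, during the phase.*

*Proof.* Say that a step *advances* $g$ if it changes $g$, closes it, decreases $r(g)$, or keeps $r(g)$ and multiplies $d(g)$ by at most $3/4$. We show that each step advances an open cluster $g$ with probability at least $1/8$, whatever happened earlier.

With probability $1/2$, the cluster $g$ is a tail. Independently, by the symmetry of the other coins, with probability at least $1/2$ at least half of its routes of rank $r(g)$ lead to heads. Condition on both events. Then $g$ picks uniformly from a set of at least $d(g)/2$ routes of rank $r(g)$.

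Fix the picks of all other tails. Call a route in this set *doomed* if one of the following holds:

- its region is used by at least $b$ other picks;
- in the absence of the pick of $g$, at least $2b$ picks remaining after line 3 would end at its last node.

The pick of $g$ causes at most $b$ other picks to be dropped in line 3. So, whatever $g$ picks, every doomed route loses the top of its region or has its last node blocked.

If at least half of the set is doomed, Lemma 4 shows that $g$ advances. Otherwise, with probability at least $1/2$, the pick of $g$ is not doomed. Its region is then used at most $b$ times, and at most $2b$ remaining picks end at its last node. So the pick survives and $g$ changes.

We have $r(g)\le L$ and $d(g)\le n^4$. By Lemma 4, $g$ can advance only $O(\log^2n)$ times before it changes or closes. A Chernoff bound and a union bound finish the proof, for $c_0$ large enough. ∎

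Suppose a phase starts with $k$ open clusters. In a step, line 3 activates at most one top for every $b$ open clusters, and line 4 blocks at most one node for every $b$ open clusters. Closed clusters stay closed. So the number of open clusters stays below $k(1+1/b)^T\le2k$ during the phase. The phase therefore activates at most $2kT/b$ tops in line 3, and blocks at most $2kT/b$ nodes.

By Lemma 5, every cluster that is open at the end of the phase contains one of these tops or two of the original $k$ open clusters. Hence at most $k/2+2kT/b\le3k/4$ clusters remain open.

It follows that each level ends with no route, as Lemma 3 requires. Level $i$ starts with at most $|U_i|$ open clusters, so summing over its phases gives
$$|B_i|\le\frac{8T}{b}\,|U_i|\le\frac{\varepsilon}{2}\,|U_i| .$$
Thus $|U_{i+1}|\le|A|+|U_i|/4$. This gives $|U_L|\le2|A|$ and $|B_L|\le\varepsilon|A|$.

All terminals lie in active clusters at the end of level $L$. So any two terminals that are connected in $H-B_L$ lie in the same cluster.

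### 3.3 Degree and Round Complexity

In one step, a node that was active gains at most $2b$ edges. A node of a region gains at most $2b$ edges of picks and at most $2b+1$ tree edges. There are $O(\log^4n)$ steps, so $F$ has maximum degree $O(\varepsilon^{-1}\log^6n)$.

A step is implemented as follows. Each region $K$ computes its rank, its top, and the number $h_K$ of its edges to unblocked nodes of heads. Each tail computes the largest rank available to it. It gives weight $h_K$ to each edge from one of its unblocked nodes to a region $K$ of that rank. If the rank is $0$, it gives weight $1$ to each of its one-edge routes to a head. It then samples one edge by weight.

Each region counts the sampled edges that enter it. If there are at most $b$, it goes through them one at a time and samples a uniform exit edge for each. Nodes count the picks that end at them, and the regions report the outcomes back in the same way. Line 5 needs a spanning forest and subtree sums. A step thus takes $\tilde O(b)$ aggregation rounds.

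Taking $B=B_L$, we have proved the following.

**Theorem 3.** *Given $H$, $A$ and $\varepsilon$, in $\tilde O(1/\varepsilon)$ aggregation rounds we can compute a node set $B$ and a spanning subgraph $F$ of $H$ such that w.h.p.:*

1. *$|B|\le\varepsilon|A|$;*
2. *$F$ has maximum degree at most $\Delta(\varepsilon)=\lceil c_1\varepsilon^{-1}\log^6n\rceil$, for a constant $c_1\ge 1$;*
3. *any two terminals that are connected in $H-B$ are connected in $F$.*

Note that $F$ may use nodes of $B$. By passing to a spanning forest, we may assume that $F$ is a forest.

## 4 Computing a Path Separator

In this section $G$ is a connected subgraph of the network with $N$ vertices. A *separating family* is a set of vertex-disjoint paths whose union is a separator of $G$. Every superset of a separator is a separator.

We start with $N$ one-vertex paths and proceed in *stages*. A stage starts with $k$ paths and ends as soon as at most $0.9k$ remain. We stop when $k<k_0$, where $k_0=\Theta(\log n)$ is sufficiently large.

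At the start of a stage we declare $\lceil k/2\rceil$ of the paths *long* and the others *short*. These are only labels. Let $\mathcal L$ and $\mathcal S$ be the two sets, and define
$$\Phi=|\mathcal L|+\sum_{P\in\mathcal S}\bigl(1+\log|P|\bigr).$$
Initially $\Phi\le2k\log n$. Any one-vertex path added later in the stage is declared long.

A stage consists of *iterations*. We shall see in Section 4.3 that every iteration starts with
$$0.4k\le|\mathcal L|\le0.55k,\qquad|\mathcal S|\le k/2. \tag{1}$$
We use the parameters
$$\rho=\lceil200\log n\rceil,\quad \Delta_0=\Delta(10^{-3}),\quad \varepsilon=\frac1{640\rho\Delta_0},\quad \lambda=\frac{k}{80\rho\,\Delta(\varepsilon)},\quad \tau=\frac{\lambda}{200\log n}.$$

### 4.1 Trimming the Long Paths

Let $R$ be the set of vertices on no path. Let $H$ be obtained from $G$ by deleting the long paths and contracting each short path to a *short node*. We maintain a set $X$ of nodes of $H$, initially empty. A node is *hot* if it is connected to a short node in $H-X$. In particular, every short node outside $X$ is hot.

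Give each long path $P$ a direction. The path may hold a *witness*, which is an edge from a vertex of $P$ to a node of $H$. That vertex is called the *tip* of $P$. Initially there are no witnesses.

The *prefix* of $P$ consists of the vertices strictly before its tip, or of all of $P$ if it has no witness. A *candidate* of $P$ is an edge from its prefix to a hot node. The path is *settled* if it has no candidate.

> **Algorithm 2: trimming**
>
> While at least $k/10$ long paths are unsettled, perform the next *trial* $j=1,2,\dots$:
>
> 1. Every unsettled path samples one of its candidates uniformly at random.
> 2. Form $H_j$ from $H-X$ by adding each sampled edge, with its end on the long path as a new leaf.
> 3. Apply Theorem 3 to $H_j$ with parameter $\varepsilon$, taking the new leaves and the short nodes as terminals. Let $(B^j,F^j)$ be the result.
> 4. A sampled edge becomes the witness of its path if its leaf is connected to a short node in $F^j$.
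> 5. Add $B^j\cap V(H)$ to $X$.

**Lemma 6.** *W.h.p., Algorithm 2 performs at most $\rho$ trials, and ends with $|X|\le k/(320\Delta_0)\le k/1000$.*

*Proof.* Each trial has at most $2k$ terminals, so $|B^j|\le2\varepsilon k$. The number of candidates of a path never increases. We show that each trial halves it for at least $k/100$ unsettled paths.

Before the sampling, fix a set $Y\subseteq V(H)$ with $|Y|\le2\varepsilon k$. Consider an unsettled path with $a$ candidates, of which $a'$ would still lead to hot nodes if $Y$ were added to $X$. Order these $a'$ candidates along the path. Call the path *$Y$-lucky* if $a'\le a/2$, or if its sample is among the first $\lceil a'/2\rceil$ of them.

Each of the $k'\ge k/10$ unsettled paths is $Y$-lucky with probability at least $1/4$, independently of the others. By a Chernoff bound, fewer than $k'/8$ are $Y$-lucky with probability at most $e^{-k'/32}\le e^{-k/320}$. There are at most $(n+1)^{2\varepsilon k}$ choices of $Y$, and $\varepsilon\le1/(2000\log n)$. So, except with probability $e^{-k/500}$, at least $k/80$ paths are $Y$-lucky for every $Y$. Since $k\ge k_0$, this holds w.h.p.

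Now take $Y=B^j\cap V(H)$, and consider a $Y$-lucky path whose leaf is not in $B^j$. If $a'\le a/2$, its number of candidates halves. Otherwise its leaf is connected to a short node in $H_j-B^j$, and hence in $F^j$. Its sample then becomes its witness, which leaves at most $\lceil a'/2\rceil-1\le a/2$ candidates. This applies to at least $k/80-2\varepsilon k\ge k/100$ paths.

A path has at most $n^2$ candidates, so it is settled after at most $2\log n+1$ halvings. By (1), there are at most $\rho$ trials. Finally, $|X|\le2\varepsilon k\rho=k/(320\Delta_0)$. ∎

### 4.2 Joining the Paths

By (1), at least $0.3k$ long paths are now settled. Call a vertex of $G$ *hot* if it belongs to a hot node. The iteration ends with the first of the following five cases that applies.

**Case 1: at most $N/2$ vertices are hot.**

Keep all long paths and the short paths whose nodes are in $X$. Add the vertices of $X\cap R$ as one-vertex paths, and discard the other short paths.

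A component of the remaining graph either consists of hot vertices or lies inside $R$. So the new family is separating. It has at most $0.55k+|X|\le0.9k$ paths, and the stage ends.

From now on, more than $N/2$ vertices are hot. Call a vertex *cold* if it lies in the prefix of a settled path, or lies in $R\setminus X$ and is not hot. There are fewer than $N/2$ cold vertices, and none of them has a hot neighbour. To *cut* a settled path means to delete its prefix from it.

**Lemma 7.** *Cutting any set of settled paths and adding the vertices of $X\cap R$ gives a separator.*

*Proof.* Every remaining vertex is hot or cold. A remaining component that contains a prefix vertex is therefore entirely cold. Every other remaining component lies inside $R$. ∎

**Case 2: at least $k/10$ settled paths have no witness.**

Cut these paths, which removes them completely, and add $X\cap R$ as one-vertex paths. By Lemma 7 the family is separating, and $|\mathcal L|$ drops by at least $k/10-k/1000$.

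Otherwise, at least $k/5$ settled paths have a witness. Call them *ready*. Let $H_c$ be the subgraph of $G$ induced by the cold vertices of $R$ and the prefixes of the ready paths. Add to $H_c$ the tip of each ready path, adjacent only to its predecessor on the path, if it has one. Apply Theorem 3 to $H_c$ with parameter $10^{-3}$ and with the tips as terminals. We obtain $(B_c,F_c)$ with $|B_c|\le k/1000$.

**Case 3: at least $k/20$ tips share a tree of $F_c$ with another tip.**

Lemma 2 gives at least $k/(160\Delta_0)$ disjoint paths between tips. Their inner vertices are cold, because tips have degree at most one in $H_c$.

Cut all ready paths, join them in pairs along these connections, and add $X\cap R$ as one-vertex paths. By Lemma 7 the family is separating. By Lemma 6, $|\mathcal L|$ drops by at least $k/(320\Delta_0)$.

Otherwise, at least $3k/20$ tips are alone in their trees of $F_c$. Disregard those whose prefix or tip meets $B_c$. This leaves a set $\Gamma_0$ of at least $k/8$ ready paths. Put
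$$Y_0=(X\cup B_c)\cap R,\qquad\text{so that }|Y_0|\le k/500 .$$

Consider the graph induced by the cold vertices of $R\setminus B_c$ and the prefixes of the paths in $\Gamma_0$. The *cell* of $P\in\Gamma_0$ is the component of this graph that contains the prefix of $P$. It is empty if the prefix is empty.

Different paths have disjoint, non-adjacent cells. Indeed, otherwise their tips would be connected in $H_c-B_c$, and hence in $F_c$. A cell has no hot neighbour, so all its neighbours in $R$ lie in $Y_0$.

Call a pair $(\Gamma,Y)$ with $\Gamma\subseteq\Gamma_0$ and $Y\subseteq Y_0$ *sealed* if every neighbour in $R$ of a cell of $\Gamma$ lies in $Y$. Thus $(\Gamma_0,Y_0)$ is sealed.

**Lemma 8.** *If $(\Gamma,Y)$ is sealed, then cutting the paths of $\Gamma$ and adding the vertices of $Y$ gives a separator.*

*Proof.* The nonempty cells of $\Gamma$ are components of the remaining graph, and they are cold. Every other remaining component lies inside $R$. ∎

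Adding all of $Y_0$ as one-vertex paths would cost more than the witnesses can gain. We therefore shrink the pair.

Given a sealed pair $(\Gamma_i,Y_i)$ with $|Y_i|>\tau$, compute a maximal matching $M_1$ between the vertices of $Y_i$ and the adjacent cells of $\Gamma_i$. Then compute a maximal matching $M_2$ between the vertices matched by $M_1$ and the cells not matched by $M_1$. Let $Y_{i+1}$ be the set of vertices matched twice. Let $\Gamma_{i+1}$ be the set of paths of $\Gamma_i$ whose cells are unmatched.

By the maximality of the two matchings, $(\Gamma_{i+1},Y_{i+1})$ is sealed. We continue as long as $|Y_{i+1}|<\frac23|Y_i|$ and $|Y_{i+1}|>\tau$. This takes $O(\log n)$ repetitions.

**Case 4: for some $i$ we have $|Y_i|>\tau$ and $|Y_{i+1}|\ge\frac23|Y_i|$.**

Cut the paths of $\Gamma_i$. Each $y\in Y_{i+1}$ is matched to two cells. Join the two corresponding paths by going from one tip through its cell to $y$, and then through the other cell to the other tip. These connections are disjoint. Add $Y_i\setminus Y_{i+1}$ as one-vertex paths.

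The new family contains all of $Y_i$, so it is separating by Lemma 8. The number $|\mathcal L|$ drops by at least $\frac23|Y_i|-\frac13|Y_i|>\tau/3$.

**Case 5: we reach a sealed pair $(\Gamma_i,Y_i)$ with $|Y_i|\le\tau$.**

At most $2(|Y_0|+|Y_1|+\cdots)\le6|Y_0|$ paths have been removed from $\Gamma_0$, so $|\Gamma_i|\ge k/10$. Hence there is a trial $j$ in which at least $k/(10\rho)$ paths of $\Gamma_i$ obtained their final witnesses.

Mark the tips of these paths in $F^j$. Every tree of $F^j$ that contains such a tip also contains a short node. Mark one short node in each of these trees. Lemma 2 gives at least $\lambda$ disjoint paths, each with a tip at one end or both. Follow each path from a tip, and stop at the first short node or at the other tip. We call the results *links*. Their inner vertices lie in $R$, because the vertices of long paths are leaves of $H_j$.

Cut the paths of $\Gamma_i$, and use each link as follows.

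- If it joins two tips, join the two long paths. Then $|\mathcal L|$ drops by one.
- If it ends at a vertex $x$ of a short path $P$, extend the long path along the link to $x$, and then along the longer side of $P$. What remains of $P$ is still short and has at most $|P|/2$ vertices. Its term in $\Phi$ drops by at least one, also when nothing remains.

Finally, add the vertices of $Y_i$ that lie on no link as one-vertex paths. By Lemma 8 the family is separating. The potential $\Phi$ drops by at least $\lambda-\tau\ge\lambda/2$, and $|\mathcal L|$ grows by at most $\tau$.

### 4.3 Round Complexity Analysis

Case 1 ends the stage. In each of Cases 2 to 5:

- $\Phi$ drops by some $\delta\ge\tau/3$;
- $|\mathcal S|$ does not grow;
- $|\mathcal L|$ grows by at most $\delta/(100\log n)$.

Since $\Phi$ starts at no more than $2k\log n$, we always have $|\mathcal L|\le\lceil k/2\rceil+k/50\le0.55k$ and $|\mathcal S|\le k/2$. As long as more than $0.9k$ paths remain, it follows that $|\mathcal L|\ge0.4k$. This proves (1).

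A stage has at most $1+6k\log n/\tau=\tilde O(1)$ iterations, and there are $O(\log n)$ stages.

Each iteration applies Theorem 3 at most $\rho+1$ times, always to a minor of $G$ and with $1/\varepsilon=\tilde O(1)$. It applies Lemma 2 at most once and computes $O(\log n)$ maximal matchings. Everything else is a component computation, a count over $G$, a sampling step, or the marking of paths in a spanning forest. The division into long and short paths is found by binary search on their identifiers. All of these are covered by Section 2.2. We conclude the following.

**Theorem 4.** *A separating family of $O(\log n)$ paths of a connected subgraph can be computed w.h.p. in $\tilde O(1)$ aggregation rounds.*

## 5 Extension to a DFS Tree

The remaining steps follow [1], with path halving as in [1, 3]. Let $G$ be connected with $N$ vertices, and let $r$ be the root.

**A single separating path.** Compute a separating family by Theorem 4. Delete $r$ from it, and call the resulting $O(\log n)$ paths *pieces*. Start with the path $P=(r)$. While $G-P$ has a component $K$ with more than $N/2$ vertices, do the following.

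1. Shorten $P$ so that it ends at its last vertex with a neighbour in $K$.
2. Extend $P$ into $K$, along a spanning tree of $K$, until it first meets a piece.
3. Continue $P$ along the longer side of that piece, and replace the piece by what remains of it.

After line 1, $K$ is still a component of $G-P$, and fewer than $N/2$ vertices lie outside it. So the next large component, if there is one, lies inside $K$ and avoids the new part of $P$. It follows by induction that every vertex of the original separator that lies in $K$ is on a piece. Such a vertex exists because $|K|>N/2$, so line 2 is always possible.

Each repetition halves a piece. After $O(\log^2n)$ repetitions, $P$ is a separator that starts at $r$.

**The recursion.** For each component $K$ of $G-P$, let $x$ be the last vertex of $P$ with a neighbour in $K$, and let $y\in K$ be such a neighbour. Make $x$ the parent of $y$, and compute a DFS tree of $K$ rooted at $y$ recursively.

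Every edge from $K$ to $P$ ends at $x$ or at an ancestor of $x$. Every edge with both ends on $P$ joins an ancestor to a descendant. There are no edges between different components. By Lemma 1 and induction, the result is a DFS tree.

The recursion has depth $O(\log n)$, so its paths form a shallow tree of the kind used in [3]. The subproblems at each depth are vertex-disjoint and connected, and by Fact 2 they run simultaneously. The whole algorithm takes $\tilde O(1)$ aggregation rounds, and succeeds w.h.p. by a union bound. Fact 1 now gives **Theorem 1**. ∎

## 6 Lower Bound

Let messages have at most $\beta=O(\log n)$ bits. Let $\ell$ be a large power of two, and choose $m=\Theta(\ell\log^2\ell)$ with
$$m\ge\max\{20\ell,\ 4(\beta+1)\,\ell\log\ell\}.$$

**The network.** For $x\in\{0,1\}^m$, the network $G_x$ has $4m$ disjoint paths of $\ell$ vertices each, called *rows*. Their $j$-th vertices form *column* $j$. It also has a complete binary tree with $\ell$ leaves, called the *highway*, whose $j$-th leaf is adjacent to all of column $j$. The root of the highway is the root of the search.

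The rows are split into $m$ groups of four. In group $i$ we add four edges:

- in column $1$, we join rows $1,2$ and rows $3,4$;
- in column $\ell$, we join rows $2,3$ and rows $4,1$ if $x_i=0$;
- in column $\ell$, we join rows $2,4$ and rows $3,1$ if $x_i=1$.

Each group then forms a cycle $Z_i$. Identifiers do not depend on $x$. The network has $n=\Theta(\ell^2\log^2\ell)$ vertices and diameter $O(\log n)$.

**Lemma 9.** *From the parents of the vertices of columns $1$ and $2$ in any DFS tree of $G_x$, one can compute a string that differs from $x$ in at most $2\ell$ positions.*

*Proof.* The highway has fewer than $2\ell$ vertices. So all but at most $2\ell$ of the cycles contain no parent of a highway vertex. Let $Z_i$ be such a cycle, and let $z$ be its vertex of least depth.

By Lemma 1, every vertex of $Z_i$ descends from $z$. The children of vertices of $Z_i$ lie in $Z_i$, so the subtree of $z$ is a DFS tree of this cycle. It is therefore a path that starts at $z$ and runs around the cycle in one direction, omitting one edge.

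Consider the three edges of $Z_i$ at the column-1 vertices of rows $1$ and $2$. At least two of them are tree edges, so the given parents show whether the direction there is from row $1$ to row $2$. In the same way they show whether it is from row $3$ to row $4$. By construction, the two answers agree exactly when $x_i=0$. ∎

**Limited information flow.** Suppose an algorithm stops after $t\le\ell-3$ rounds and succeeds with probability at least $2/3$ on every $G_x$. Fix its random bits so that it succeeds on at least $\frac23 2^m$ strings $x$.

Let $V_j$ consist of columns $1,\dots,j$, together with the highway vertices that have one of the first $j$ leaves in their subtree. The initial states in $V_{\ell-1}$ do not depend on $x$.

For $j\le\ell-2$, a neighbour of $V_j$ outside $V_{j+1}$ is a child of an ancestor of leaf $j$ that does not itself lie on the path to that leaf. There are at most $\log\ell$ such vertices, each with one edge to $V_j$. Hence the states in $V_j$ after a round are determined by the states in $V_{j+1}$ before it and at most $\log\ell$ messages.

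By induction, the outputs in $V_2\subseteq V_{\ell-1-t}$ take at most $2^{(\beta+1)t\log\ell}\le2^{m/4}$ values as $x$ varies. By Lemma 9, each value is correct for at most
$$\sum_{i\le2\ell}\binom mi\le2^{m/2}$$
strings, where we used $2\ell\le m/10$. So the algorithm succeeds on at most $2^{3m/4}<\frac232^m$ strings, a contradiction.

Every algorithm therefore needs more than $\ell-3=\Omega(\sqrt n/\log n)$ rounds. This proves **Theorem 2**. ∎

## 7 Conclusion

We showed that the randomized round complexity of DFS in the CONGEST model is $\tilde\Theta(D+\sqrt n)$ in the worst case, and $\tilde O(D)$ on networks that exclude a fixed minor. The main tool is a shallow tree of low-degree clusters that is built before any DFS tree is known.

We made no attempt to optimize the polylogarithmic factor, and it is large. The algorithm also relies on randomness, both in the merging steps and in the trimming. It would be interesting to obtain the same bound deterministically.

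## References

[1] A. Aggarwal and R. J. Anderson. A random NC algorithm for depth first search. *Combinatorica* 8, 1988.

[2] B. Awerbuch. A new distributed depth-first-search algorithm. *Information Processing Letters* 20, 1985.

[3] S. Baswana, S. K. Gupta and A. Tulsyan. Fault tolerant and fully dynamic DFS in undirected graphs: simple yet efficient. arXiv, 2018.

[4] S. Bhattacharya, E. Farokhnejad, T. Saranurak and H. Wang. Connectivity oracles under vertex failures via a simple and fast low-degree Steiner forest decomposition. arXiv:2609.02388, 2026.

[5] Y.-J. Chang, M. Farach-Colton, T.-S. Hsu and M.-T. Tsai. Streaming complexity of spanning tree computation. *STACS*, 2020.

[6] B. Chor, M. Fellows and D. Juedes. Linear kernels in linear time, or how to save $k$ colors in $O(n^2)$ steps. *WG*, 2004.

[7] K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *Journal of the ACM* 42, 1995.

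[8] A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg and R. Wattenhofer. Distributed verification and hardness of distributed approximation. *SIAM Journal on Computing* 41, 2012.

[9] M. Dinitz, M. M. Halldórsson, T. Izumi and C. Newport. Distributed minimum degree spanning trees. *PODC*, 2019.

[10] R. Duan and S. Pettie. Connectivity oracles for graphs subject to vertex failures. *SIAM Journal on Computing* 49, 2020.

[11] M. Fürer and B. Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. *Journal of Algorithms* 17, 1994.

[12] M. Ghaffari, C. Grunau and J. Qu. Nearly work-efficient parallel DFS in undirected graphs. *SPAA*, 2023.

[13] M. Ghaffari and B. Haeupler. Low-congestion shortcuts for graphs excluding dense minors. *PODC*, 2021.

[14] M. Ghaffari and M. Parter. Near-optimal distributed DFS in planar graphs. *DISC*, 2017.

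[15] M. Ghaffari and G. Zuzic. Universally-optimal distributed exact min-cut. *PODC*, 2022.

[16] A. V. Goldberg, S. A. Plotkin and P. M. Vaidya. Sublinear-time parallel algorithms for matching and related problems. *Journal of Algorithms* 14, 1993.

[17] B. Jauregui, P. Montealegre and I. Rapaport. Deterministic distributed DFS via cycle separators in planar graphs. *PODC*, 2025.

[18] M.-Y. Kao. All graphs have cycle separators and planar directed depth-first search is in DNC. *AWOC*, 1988.

[19] Y. Long and T. Saranurak. Near-optimal deterministic vertex-failure connectivity oracles. *FOCS*, 2022.

[20] M. Luby. A simple parallel algorithm for the maximal independent set problem. *SIAM Journal on Computing* 15, 1986.

[21] D. Peleg and V. Rubinovich. A near-tight lower bound on the time complexity of distributed minimum-weight spanning tree construction. *SIAM Journal on Computing* 30, 2000.

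[22] R. E. Tarjan. Depth-first search and linear graph algorithms. *SIAM Journal on Computing* 1, 1972.

[23] G. Zuzic, G. Goranci, M. Ye, B. Haeupler and X. Sun. Universally-optimal distributed shortest paths and transshipment via graph-based $\ell_1$-oblivious routing. *SODA*, 2022.
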